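\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\mcl}{\mathcal}
\newcommand{\Piv}{\mathrm{Piv}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Quenched convergence of percolation on critical Ising clusters\\ to CLE percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
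\maketitle

\begin{abstract}
The critical FK--Ising model is Bernoulli percolation on the spin clusters of the critical Ising model. Its interfaces and the spin interfaces are known to converge jointly to a coupled pair consisting of a $\CLE_{16/3}$ and a $\CLE_3$. We prove on the square lattice that this convergence is quenched: the conditional law of the percolation given all of the spins converges to the conditional law of the $\CLE_{16/3}$ given the $\CLE_3$. This answers a question of Cahen, Garban and Sep\'ulveda. It follows that the CLE percolation of Miller, Sheffield and Werner in $\CLE_3$ is conditionally independent in disjoint regions, and that the Swendsen--Wang dynamics has a scaling limit. Along the way we show that an Ising observable which is insensitive to the resampling of small squares is, in the limit, a function of the $\CLE_3$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}

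The conformal loop ensembles $\CLE_\kappa$, $\kappa\in(8/3,8)$, are conformally invariant random families of non-crossing loops in a simply connected domain~\cite{She09,SW12}. They are meant to describe all of the interfaces of a critical lattice model at once, in the way that Schramm's SLE~\cite{Sch00} describes one of them. For $\kappa\le4$ the loops are simple and disjoint. For $\kappa>4$ they touch themselves and one another.

Both regimes appear in the Ising model. Let $D$ be a Jordan domain, and let $\sigma$ be the critical Ising model with $+$ boundary conditions on a square lattice approximation of $D$ with mesh $\delta$. The collection $\Gamma^\delta$ of its interfaces converges to a nested $\CLE_3$~\cite{BH19}. Now open each edge whose endpoints have equal spins, independently with probability $p=2-\sqrt2$. The resulting configuration $\omega$ is the critical FK--Ising model, and its interfaces converge to a nested $\CLE_{16/3}$~\cite{KS19,KS16}. We color each interface of $\omega$ by the spin of the cluster that it bounds, and write $\Omega^\delta$ for the colored collection. Given $\sigma$, it is the set of interfaces of a Bernoulli percolation in a random fractal environment.

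Miller, Sheffield and Werner~\cite{MSW17} found the continuum counterpart, which they called \emph{CLE percolation}. It is a coupling $(\Gamma,\Omega)$ of a $\CLE_3$ with a colored $\CLE_{16/3}$, in which $\Omega$ is not determined by $\Gamma$~\cite{MSW20}. K\"ohler-Schindler and Lehmkuehler~\cite{KSL} proved that $(\Gamma^\delta,\Omega^\delta)$ converges in law to this coupling.

That is an annealed statement: it averages over the environment. It does not say that percolation on a typical spin configuration resembles CLE percolation in the corresponding $\CLE_3$. Nor does it say that CLE percolation has the spatial independence that its name suggests. Cahen, Garban and Sep\'ulveda~\cite[Section~8]{CGS26} recently drew attention to this gap and asked whether the conditional law of $\Omega$ given $\Gamma$ is the limit of the discrete conditional laws. We show that it is. Write $\mcl Q^\delta$ for the conditional law of $\Omega^\delta$ given $\sigma$, and $\mcl Q(\Gamma)$ for the conditional law of $\Omega$ given $\Gamma$.

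\begin{thm}\label{thm-main}
As $\delta\to0$, the pair $(\Gamma^\delta,\mcl Q^\delta)$ converges in law to $(\Gamma,\mcl Q(\Gamma))$, where probability measures on loop collections carry the weak topology.
\end{thm}

Equivalently, $\mcl Q^\delta\to\mcl Q(\Gamma)$ in probability in any coupling in which $\Gamma^\delta\to\Gamma$ in probability. The law of $(\Gamma,\Omega)$ is conformally invariant, so this is a quenched conformal invariance theorem for percolation on Ising clusters. It also lets us carry the defining properties of Bernoulli percolation to the continuum. By the restriction of a loop collection to an open set $U$ we mean the family of its arcs that lie in $U$.

\begin{thm}\label{thm-indep}
Given $\Gamma$, the restrictions of $\Omega$ to pairwise disjoint open subsets of $D$ are independent. For each open $U\subset D$, the conditional law of the restriction of $\Omega$ to $U$ depends only on the restriction of $\Gamma$ to $U$.
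\end{thm}

The Swendsen--Wang dynamics~\cite{SwW87} alternates two operations. From $\sigma_n$ one samples $\omega_n$ as above. One then obtains $\sigma_{n+1}$ by giving independent uniform signs to the clusters of $\omega_n$, with the boundary cluster kept equal to $+$.

\begin{cor}\label{cor-sw}
Start the Swendsen--Wang dynamics from equilibrium. The sequence $(\Gamma_n^\delta,\Omega_n^\delta)_{n\ge0}$ converges in law to the stationary Markov chain in which $\Omega_n$ is sampled from $\mcl Q(\Gamma_n)$, and $\Gamma_{n+1}$ is the $\CLE_3$ obtained by recoloring the clusters of $\Omega_n$.
\end{cor}

Theorem~\ref{thm-main} is closest in spirit to the quenched convergence of percolation on uniform triangulations, proved by Holden and Sun~\cite{HS23} with dynamical percolation. It is also related to the quenched theory of Voronoi percolation~\cite{AGMT16,Van18}, where crossing probabilities concentrate around deterministic values. In our setting the environment is itself critical, and its large scale part survives in the limit. We treat only the Ising model on the square lattice (the paper~\cite{CGS26} is written for the triangular lattice), and we make no claim about other Potts models.

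It may seem that Theorem~\ref{thm-main} should follow from the joint convergence, since $\Gamma^\delta$ determines $\sigma$. But the limit retains only the macroscopic loops, and conditioning does not commute with weak limits. The spins could hold microscopic information that biases $\omega$ and is invisible in $\Gamma$. The content of the theorem is that they do not.

\subsection*{Overview of proof strategy: erasing the lattice by resampling}

Our starting point is the resampling argument of Gwynne, Miller and Qian~\cite{GMQ21}. To identify two laws on loop configurations in an annulus, they cut the annulus into simply connected pieces, resample the pieces, and alternate between different cuts. They then couple two copies of this Markov chain so that the copies coincide exactly after finitely many steps. Whatever the chain preserves must be the same for both starting points.

We apply this idea to two spin configurations which have the same macroscopic loops but are otherwise unrelated. The cuts are three grids of small squares. We show that three resampling steps, one for each grid, make the two configurations equal at every vertex of a given compact set. Call an observable \emph{stable} if such steps barely change it (Definition~\ref{def-stable}). A stable observable then has nearly the same value on both configurations, so its limit is a function of $\Gamma$. In~\cite{GMQ21} it suffices for the coupling to succeed with positive probability, thanks to the ergodic decomposition. Our observables are only approximately preserved, so we need it to succeed with probability close to one, uniformly in the mesh.

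It remains to show that quenched expectations $\EE[F(\Omega^\delta)\mid\sigma]$ are stable. The effect of one square is controlled by the quenched probability that it is pivotal. We therefore prove that two independent percolations on the same spins rarely have a common pivotal square: the corresponding exponent is strictly larger than $2$.

Section~\ref{sec-prelim} contains the definitions and the results that we quote. Section~\ref{sec-stable} proves that quenched expectations are stable. Section~\ref{sec-coupling} constructs the coupling and deduces the theorems above. Appendix~\ref{sec-app} contains two routine lemmas.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $\Lambda_r(x)=x+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$, and $B(z,r)$ for the Euclidean disk. Paths are nearest-neighbor paths. The positive constants $c$ and $C$ may change from line to line. We do not comment on roundings by a bounded number of lattice steps.

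The inverse temperature is $\beta=\frac12\log(1+\sqrt2)$. We realize $\omega$ using Bernoulli$(p)$ variables $\xi_e$, independent of each other and of $\sigma$: the edge $e$ is open if $\xi_e=1$ and its endpoints have equal spins. Boundary edges are open. We write $\omega^\pm$ for the set of open edges whose endpoints have spin $\pm$. The infinite-volume law of $(\sigma,\xi)$ is denoted by $\PP_\infty$.

\subsection{Loops, arcs and local observables}

Curves and loops are oriented and viewed modulo increasing reparameterization, with the uniform distance $d$. We use the Polish space of locally finite loop collections from~\cite{BH19}. Two collections are close if their large loops can be matched so that matched loops are close. A colored collection is a pair $\Omega=(\Omega^+,\Omega^-)$.

Spin interfaces have $+$ on their left. They turn left when there is a choice, and their corners are rounded so that they are simple and disjoint. FK interfaces have the open cluster on their left, and we discard the loop that runs around the outside of the domain.

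An \emph{arc} of a loop is its restriction to a non-trivial time interval, going at most once around. Let $U\subset D$ be open. Let $\alpha$ be a curve and let $\rho>0$ be such that $\diam\alpha\ge3\rho$ and the closed $2\rho$-neighborhood of $\alpha$ lies in $U$. For a loop collection $\mcl L$, set
\[
f_{\alpha,\rho}(\mcl L)=\rho\wedge\inf\{d(a,\alpha): a\text{ is an arc of a loop of }\mcl L\}.
\]
This function is continuous, and it ignores arcs of diameter less than $\rho$. Countably many of these functions determine the set of arcs in $U$, and they generate the $\sigma$-algebra of the restriction to $U$. A \emph{local observable in $U$} is a Lipschitz function of finitely many of the variables $f_{\alpha,\rho}(\Omega^\pm)$. Products of local observables are local observables.

\subsection{Scaling limits and crossing estimates}

We discretize $D$ as in~\cite{BH19} and use the following result as a black box.

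\begin{thm}[\cite{BH19,KS19,KS16,MSW17,KSL}]\label{thm-known}
The pair $(\Gamma^\delta,\Omega^\delta)$ converges in law to a pair $(\Gamma,\Omega)$. Here $\Gamma$ is a nested $\CLE_3$, $\Omega$ is a colored nested $\CLE_{16/3}$, and $\Gamma$ is a measurable function of $\Omega$.
\end{thm}

A reader who wishes to rely only on the original form of~\cite{KS19,KS16} may take $\partial D$ to be analytic; our arguments use no regularity of $\partial D$. Our proofs of Theorems~\ref{thm-main} and~\ref{thm-indep} need only the convergence of the two marginals, provided that one works along a subsequence on which the joint law converges.

We also use three facts about the critical FK--Ising model on $\ZZ^2$.

\begin{itemize}
\item[(F1)] \emph{Crossings}~\cite{CDH16,DMT21}. For each $L$ there is $c>0$ with the following property. If two opposite sides of a discrete topological rectangle are at extremal distance at most $L$, then they are joined by an open path with probability at least $c$, under any boundary conditions. The same holds for dual paths. Consequently, the number of distinct clusters crossing an annulus of fixed shape has an exponential tail, uniformly in the scale.

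\item[(F2)] \emph{Four arms}~\cite{CDH16,DMT21}. Let $\pi(r,R)$ be the probability that the annulus between $\partial\Lambda_r$ and $\partial\Lambda_R$ contains two distinct open clusters that cross it. Let $\pi(R)$ be the probability that, after an edge $e$ is removed, its endpoints are joined to $\partial\Lambda_R(e)$ but not to each other within $\Lambda_R(e)$. Then $\pi(R)\asymp\pi(r)\pi(r,R)$ and $\pi(r,R)\ge c(r/R)^{2-c}$.

\item[(F3)] \emph{Separation}~\cite[Section~3]{DM22}. For each $\eta>0$ there is $a>0$ such that, for every $r$, the following holds with probability at least $1-\eta$. The interfaces which cross the annulus between $\partial\Lambda_r$ and $\partial\Lambda_{2r}$ have their inner endpoints at mutual distance at least $ar$, and likewise their outer endpoints.
\end{itemize}

By (F2), the quantity $m(r):=r^2\pi(r)$ satisfies
\begin{equation}\label{eqn-m}
m(r)\ge c\qquad\text{and}\qquad m(r)\le C(r/R)^c\,m(R)\quad\text{for }r\le R .
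\end{equation}
The next two lemmas are proved in Appendix~\ref{sec-app}. We refer to part~(i) of the first as \emph{mixing}.

\begin{lem}\label{lem-mixing}
Let $K$ be a compact subset of a bounded open set $O$. The following hold on a sufficiently fine lattice, with constants that are unchanged by translations and dilations.
\begin{itemize}
\item[(i)] Given any spins outside $O$, the law of $(\sigma,\xi)$ in $K$ has density between $1/C$ and $C$ with respect to its law under $\PP_\infty$.
\item[(ii)] Given any spins outside $O$, the members of a fixed finite family of topological rectangles in $K$ are all crossed by $+$ paths with probability at least $c$. The same holds for $-$ paths.
\item[(iii)] Under $\PP_\infty$, a path of constant spin joins $\partial\Lambda_r$ to $\partial\Lambda_R$ with probability at most $C(r/R)^c$.
\end{itemize}
\end{lem}

\begin{lem}\label{lem-arcs}
There is a Borel set of full measure for $\Omega$ whose points are separated by countably many local observables in $D$.
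\end{lem}

\subsection{Stable observables}

An \emph{$\ep$-grid} is a translate of $(\ep\ZZ\times\mathbb R)\cup(\mathbb R\times\ep\ZZ)$. Its \emph{squares} are the components of its complement. Vertices within distance $\delta$ of $\partial S$ count as lying outside the square $S$. Thus the spins in different squares are conditionally independent given all other spins.

\begin{defn}\label{def-stable}
Let $U\subset D$ be open. A uniformly bounded family $X^\delta$ of functions of $\sigma$ is \emph{stable in $U$} if $X^\delta$ depends only on the spins in a fixed compact subset of $U$, and
\[
\lim_{\ep\to0}\limsup_{\delta\to0}\mcl E^\delta(\ep)=0,\qquad\text{where}\quad
\mcl E^\delta(\ep):=\sup_G\sum_{S}\EE\big[\Var(X^\delta\mid\sigma\text{ outside }S)\big].
\]
The supremum is over $\ep$-grids $G$, and the sum is over the squares of $G$.
\end{defn}

Our main results follow from the next two theorems, which are proved in Sections~\ref{sec-stable} and~\ref{sec-coupling} respectively.

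\begin{thm}\label{thm-stable}
If $F$ is a local observable in $U$, then $X^\delta=\EE[F(\Omega^\delta)\mid\sigma]$ is stable in $U$.
\end{thm}

\begin{thm}\label{thm-msrble}
Let $X^\delta$ be stable in $U$, and let $(\Gamma,X)$ be a subsequential limit in law of $(\Gamma^\delta,X^\delta)$. Then $X$ is a measurable function of the restriction of $\Gamma$ to $U$.
\end{thm}

\section{Quenched expectations are stable}\label{sec-stable}

In Sections~\ref{sec-extend} and~\ref{sec-two} we work on $\ZZ^2$ with $\PP=\PP_\infty$. Let $A_x(r,R)$ be the event that the restriction of $\omega^+$ to the annulus between $\partial\Lambda_r(x)$ and $\partial\Lambda_R(x)$ has two distinct clusters crossing that annulus. Set
\[
q(r,R):=\EE\big[\PP[A_0(r,R)\mid\sigma]^2\big].
\]
This is the probability that two independent percolations on the same spins both have four arms.

\begin{prop}\label{prop-two}
There are $c,C,r_*>0$ such that $q(r,R)\le C(r/R)^{2+c}$ whenever $r_*\le r<R$.
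\end{prop}

We will show that a square with four arms in both percolations contributes to the Fourier spectrum of a single function of $\xi$ whose second moment is bounded. Different scales contribute to different parts of the spectrum, so $(R/r)^2q(r,R)$ is summable over dyadic $r$. The use of spectral moments comes from~\cite{GPS10}. Counting crossing clusters is a device from~\cite{vdBN21}, and the passage from summability to a better exponent is as in~\cite{TV23}.

Fix $R$. Let $Z$ be the number of clusters of $\omega^+$ in $\Lambda_R$ which meet both $\Lambda_{3R/4}$ and $\partial\Lambda_R$. By (F1), $\EE[Z^2]\le C$. For an edge $e$ of $\Lambda_{3R/4}$, let $\Piv_e$ be the event that its endpoints lie in distinct clusters of $\omega^+\setminus\{e\}$ in $\Lambda_R$, both of which reach $\partial\Lambda_R$. Let $\nabla_e$ denote the difference between the values of a function at $\xi_e=1$ and at $\xi_e=0$. Then
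\begin{equation}\label{eqn-grad}
\nabla_eZ=-\one_{\Piv_e}.
\end{equation}
For $x\in\Lambda_{R/2}$, let $A_x(r)$ be defined like $A_x(r,R)$, but with $\partial\Lambda_R$ as the outer boundary. Set $q_x(r):=\EE[\PP[A_x(r)\mid\sigma]^2]$. The event $A_x(r)$ increases with $r$, and $q_x(r)\ge q(r,2R)$.

\subsection{Extending four arms to an edge}\label{sec-extend}

The only geometric input concerns a single percolation.

\begin{lem}\label{lem-extend}
For each $\eta>0$ there are $c_\eta,r_\eta>0$ such that the following holds. Let $r_\eta\le r\le R/100$, let $x\in\Lambda_{R/2}$, and let $e$ be an edge of $\Lambda_{r/8}(x)$. Let $\mcl G$ be generated by $(\sigma,\xi)$ outside the interior of $\Lambda_{4r}(x)$. Then
\[
\PP[\Piv_e\mid\mcl G]\ge c_\eta\,\pi(r)\big(\PP[A_x(r)\mid\mcl G]-\eta\one_{A_x(4r)}\big).
\]
\end{lem}

\begin{proof}
We follow the gluing procedure for flower domains in~\cite{DM22}, keeping track of spins.

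\medskip\noindent\textit{Step 1: the outer exploration.}
Follow all interfaces of $\omega$ from $\partial\Lambda_{2r}(x)$ inward, until they return or hit $\Lambda_r(x)$. Reveal all edges outside the unexplored component that contains $\Lambda_r(x)$. If some interface hits $\Lambda_r(x)$, then the boundary of this component consists of alternating open and dual paths, called \emph{petals}. They meet at the \emph{tips} of the interfaces on $\partial\Lambda_r(x)$. Reveal also the spins on the open petals and outside the component.

Let $\mcl O$ be the event that the tips are at mutual distance at least $ar$, and that there are two open petals $P_1,P_2$ of spin $+$ which revealed edges of $\Lambda_R$ join to $\partial\Lambda_R$ but not to each other. An open path from $\partial\Lambda_R$ can enter the unexplored component only through an open petal. So two such petals exist on $A_x(r)$. Since $A_x(r)\subset A_x(4r)\in\mcl G$, (F3) and mixing show that for small $a=a(\eta)$,
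\[
\PP[\mcl O\mid\mcl G]\ge\PP[A_x(r)\mid\mcl G]-\eta\one_{A_x(4r)}.
\]

\noindent\textit{Step 2: the inner exploration.}
Explore in the same way from $\partial\Lambda_{r/8}(e)$ outward to $\partial\Lambda_{r/4}(e)$, revealing everything inside. Let $\mcl I$ be the event that the tips are at mutual distance at least $a'r$, and that there are two open petals $P_1',P_2'$ of spin $+$ which revealed edges other than $e$ join to the two endpoints of $e$ but not to each other.

Four arms from $e$ to distance $r/4$, with both open arms of spin $+$, have probability at least $\pi(r/4)/4$. By (F3) and mixing, four arms to distance $r/16$ together with poorly separated tips have probability at most $o_{a'}(1)\,\pi(r/16)$. By (F2) we can fix $a'$ so that $\PP[\mcl I]\ge c\pi(r)$. The event $\mcl I$ is determined in $\Lambda_{r/2}(x)$, and $\mcl O$ is determined outside the interior of $\Lambda_r(x)$. So mixing gives
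\[
\PP[\mcl I\cap\mcl O\mid\mcl G]\ge c\pi(r)\,\PP[\mcl O\mid\mcl G].
\]

\noindent\textit{Step 3: gluing.}
Condition on both explorations, and assume $\mcl I\cap\mcl O$. On the unexplored annular domain, $\omega$ has the FK law with all open petals wired together, conditioned on there being no open path between petals of opposite spins. Let $\mcl H$ be the event that $P_1$ is joined to $P_1'$, that $P_2$ is joined to $P_2'$, and that no other pair of open petals is joined in this domain. This event implies $\Piv_e$, and it is contained in the conditioning event. It therefore suffices to bound its unconditioned FK probability from below.

Each petal bounds a pocket of the unexplored domain, together with the arc of the square between its two tips. Put $b=(a\wedge a')r$. The circles about one of these tips with radii in $(b/3,2b/3)$ join the arc to the petal inside the pocket. Hence the petal is at bounded extremal distance from the far end of any tube of width comparable to $b$, and length $O(r)$, attached to this part of the arc.

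Choose two disjoint such tubes in the annulus between $\Lambda_{r/4}(e)$ and $\partial\Lambda_r(x)$, joining the pocket of $P_i$ to that of $P_i'$ for $i=1,2$. They divide this annulus into two parts. We require an open path from $P_i$ to $P_i'$ through each tube. In each of the two parts, we require that all dual petals whose pockets open onto it are joined to each other by dual paths within that part and those pockets. These four requirements concern disjoint sets of edges, and the number of petals is bounded in terms of $a$ and $a'$. By (F1) and the FKG inequality, each has probability at least $c_\eta$ given all other edges. Together they imply $\mcl H$.
\end{proof}

\subsection{Four arms in two percolations}\label{sec-two}

\begin{proof}[Proof of Proposition~\ref{prop-two}]
Given $\sigma$, expand $Z=\sum_I\widehat Z(I)\chi_I$, where $I$ ranges over sets of edges and $\chi_I=\prod_{e\in I}(\xi_e-p)/\sqrt{p(1-p)}$. Put $\nu(I):=\EE[\widehat Z(I)^2]$, so that $\sum_I\nu(I)=\EE[Z^2]\le C$.

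Fix $\eta=1/100$, and let $r$ and $x$ be as in Lemma~\ref{lem-extend}. Let $\mcl B$ be the set of edges of $\Lambda_{r/2}(x)$, and define
\[
h:=\EE[Z\mid\sigma,\xi|_{\mcl B}],\qquad Y:=\PP[A_x(4r)\mid\sigma].
\]
The variable $Y$ is $\mcl G$-measurable, and $\EE[Y^2]=q_x(4r)$. For distinct $e,e'\in\mcl B$, Parseval's identity gives
\begin{equation}\label{eqn-parseval}
\sum_{I\subset\mcl B,\ e\in I}\nu(I)=p(1-p)\,\EE[(\nabla_eh)^2],\qquad
\sum_{I\subset\mcl B,\ e,e'\in I}\nu(I)=p^2(1-p)^2\,\EE[(\nabla_e\nabla_{e'}h)^2].
\end{equation}

\noindent\textit{Step 1: first moment.}
Let $e$ be an edge of $\Lambda_{r/8}(x)$. We have $\EE[Y\one_{A_x(r)}]\ge q_x(r)$, because $Y\ge\PP[A_x(r)\mid\sigma]$. So Lemma~\ref{lem-extend} gives
\[
\EE[Y\one_{\Piv_e}]\ge c\pi(r)\big(q_x(r)-\eta q_x(4r)\big).
\]
Let $J_e$ be the event that $\omega$ has four arms from $e$ to distance $r/4$. It contains $\Piv_e$ and is determined by $(\sigma,\xi|_{\mcl B})$. By~\eqref{eqn-grad}, the Cauchy--Schwarz inequality and mixing,
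\[
\EE[Y\one_{\Piv_e}]=\EE[Y\one_{J_e}|\nabla_eh|]\le\big(C\pi(r)q_x(4r)\big)^{1/2}\,\EE[(\nabla_eh)^2]^{1/2}.
\]
We combine these bounds, use the inequality $u_+^2/v\ge\eta(u-\eta v)$, and sum over $e$. This gives, for some $c_1>0$,
\begin{equation}\label{eqn-first}
\sum_{I\subset\mcl B}|I|\,\nu(I)\ge c_1m(r)\big(q_x(r)-2\eta q_x(4r)\big).
\end{equation}

\noindent\textit{Step 2: second moment.}
Let $e,e'\in\mcl B$ be at distance $s>0$. By~\eqref{eqn-grad}, $|\nabla_e\nabla_{e'}Z|\le1$. If this quantity is not zero, then $\Piv_e$ holds for some value of $\xi_{e'}$, and $\Piv_{e'}$ holds for some value of $\xi_e$. In that case $A_x(4r)$ occurs, and so does the following event $J$, which is determined in $\Lambda_{2r}(x)$. There are four arms from each of $e,e'$ to distance $s/3$ and, if $s<r/4$, four arms across the annulus about $e$ with radii $2s$ and $r$.

Hence $|\nabla_e\nabla_{e'}h|\le Y\,\PP[J\mid\sigma,\xi|_{\mcl B}]$. Mixing and (F2) give
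\[
\EE[(\nabla_e\nabla_{e'}h)^2]\le\EE[Y^2\one_J]\le Cq_x(4r)\,\pi(s)\pi(r).
\]
In the same way, $\EE[(\nabla_eh)^2]\le Cq_x(4r)\pi(r)$ for every $e\in\mcl B$. By~\eqref{eqn-m}, the sum of $\pi(s)$ over $e'$ is at most $Cm(r)$. So~\eqref{eqn-parseval} yields
\begin{equation}\label{eqn-second}
\sum_{I\subset\mcl B}|I|^2\,\nu(I)\le Cm(r)^2q_x(4r).
\end{equation}

\noindent\textit{Step 3: summing over scales.}
By~\eqref{eqn-second}, if $L$ is a large constant then the sets with $|I|>Lm(r)$ contribute at most $c_1\eta\, m(r)q_x(4r)$ to the left side of~\eqref{eqn-first}. Therefore
\[
q_x(r)\le3\eta\,q_x(4r)+C\sum_{I\subset\mcl B}\frac{|I|}{m(r)}\one_{\{|I|\le Lm(r)\}}\,\nu(I).
\]
Put $b(r):=r^{-2}\sum_{x\in\Lambda_{R/2}}q_x(r)$. A non-empty set $I$ is contained in $\mcl B$ for at most $Cr^2$ values of $x$, so
\[
b(r)\le48\eta\,b(4r)+C\sum_I\frac{|I|}{m(r)}\one_{\{|I|\le Lm(r)\}}\,\nu(I).
\]
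Sum this over dyadic $r\in[r_\eta,R/100]$. By~\eqref{eqn-m}, the resulting coefficient of each $\nu(I)$ is bounded. Also $48\eta<1/2$, and $b(r)\le C$ when $r\asymp R$. Hence $\sum_rb(r)\le C$. Set $g(r,R):=(R/r)^2q(r,R)$. Since $q_x(r)\ge q(r,2R)$, we have shown that for all $R$,
\begin{equation}\label{eqn-sum}
\sum_{r\text{ dyadic},\ r_\eta\le r\le R/200}g(r,R)\le C_0 .
\end{equation}

\noindent\textit{Step 4: improving the exponent.}
Given $\sigma$, events in disjoint annuli are independent. Together with mixing, this gives $g(r_0,R)\le C_1\,g(r_0,r/2)\,g(r,R)$ whenever $4r_0\le r\le R/2$. Fix an integer $k\ge2C_0C_1$. Suppose that $r_0\ge r_\eta$ and $R\ge2^{k+12}r_0$. By~\eqref{eqn-sum}, one of the $k$ largest dyadic numbers $r\le R/200$ satisfies $g(r,R)\le C_0/k$. For this $r$ we have $g(r_0,R)\le\frac12g(r_0,r/2)$ and $r/2\ge2^{-k-10}R$. Iterating until the ratio of the radii is bounded gives $g(r_0,R)\le C(r_0/R)^c$.
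\end{proof}

\subsection{Stability: proof of Theorem~\ref{thm-stable}}

We return to the lattice of mesh $\delta$ in $D$, and measure radii in Euclidean units. The variable $X^\delta$ depends only on the spins in a compact set $K\subset U$. Let $\rho>0$ be smaller than $\dist(K,\partial D)/4$ and smaller than each of the parameters $\rho$ appearing in $F$. Constants may depend on $F$.

Let $S$ be a square of side $\ep$ with center $x$ which meets $K$. Consider two spin configurations that agree outside $S$, and use the same $\xi$ for both. The two percolations agree outside $\Lambda_\ep(x)$. Write $A^+_x=A_x$, and define $A_x^-$ in the same way using $\omega^-$.

Suppose that $A^+_x(\ep,s)$ fails. Then at most two interface arcs of $\omega^+$ cross the corresponding annulus. So, in each configuration, at most one loop meets $\Lambda_\ep(x)$ and leaves $\Lambda_s(x)$. This loop consists of an excursion from $\Lambda_\ep(x)$, which is common to both configurations, followed by a piece inside $\Lambda_s(x)$. Its two versions are therefore at distance at most $3s$. Every other loop is either common to both configurations or contained in $\Lambda_s(x)$. It follows that each $f_{\alpha,\rho'}(\Omega^{\delta,+})$ changes by at most $3s$. The same holds for the color $-$.

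Next, let $O_x$ be the event that an open path joins $\partial\Lambda_\ep(x)$ to $\partial\Lambda_{\rho/4}(x)$. If $O_x$ fails, then all affected loops have diameter less than $\rho$, and $F$ does not change.

All of these events are determined outside $S$. Averaging over $\xi$, we find that the oscillation of $X^\delta$ over the spins in $S$ is at most
\[
V_S:=C\sum_\pm\ \sum_{k\ge0,\ 2^k\ep\le\rho}2^k\ep\ \PP\big[A_x^\pm(\ep,2^k\ep)\cap O_x\mid\sigma\big],
\]
where $A^\pm_x(\ep,\ep)$ is the sure event. By mixing, Proposition~\ref{prop-two}, the spin-flip symmetry of $\PP_\infty$ and Lemma~\ref{lem-mixing}(iii), for small $\delta$ we have
\[
\|V_S\|_2\le C\ep\sum_{k\ge0}\min\{2^{-ck},2^k\ep^{c}\}.
\]
The sum tends to $0$ with $\ep$, by dominated convergence. Only $O(\ep^{-2})$ squares meet $K$, and the other squares contribute nothing. Hence $\limsup_{\delta\to0}\mcl E^\delta(\ep)\to0$ as $\ep\to0$. \qed

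\section{Stable observables are determined by the $\CLE_3$}\label{sec-coupling}

Throughout Sections~\ref{sec-swap} to~\ref{sec-three}, we fix an open set $U\subset D$ and couplings $(\sigma,\wt\sigma)$ of two copies of the Ising model, along a sequence of meshes $\delta\to0$. We assume that
\begin{equation}\label{eqn-hyp}
(\Gamma^\delta,\wt\Gamma^\delta)\to(\Gamma,\wt\Gamma)\text{ in law, where $\Gamma$ and $\wt\Gamma$ a.s.\ have the same arcs in $U$.}
\end{equation}
Theorem~\ref{thm-msrble} will follow from the next statement.

\begin{prop}\label{prop-coupling}
If $X^\delta$ is stable in $U$, then $X^\delta(\sigma)-X^\delta(\wt\sigma)\to0$ in probability.
\end{prop}

Section~\ref{sec-swap} gives a general way to couple two resamplings. Section~\ref{sec-one} shows that it produces exact agreement in the bulk of one square. Section~\ref{sec-three} removes the remaining disagreement using two more grids.

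\subsection{Coupling two resamplings}\label{sec-swap}

The following lemma is a form of disagreement percolation~\cite{vdB93}, combined with cluster swapping~\cite{CMR98,She05}.

\begin{lem}\label{lem-swap}
Let $\sigma'$ and $\wt\sigma'$ be independent Ising configurations, conditioned to take prescribed values on vertex sets $E$ and $\wt E$ respectively. Both sets are assumed to contain the boundary. Call a path \emph{bad} if $\sigma'$ is constant along it and $\wt\sigma'=-\sigma'$ along it. Then one can construct $\wt\sigma''$, with the same law as $\wt\sigma'$, such that every vertex at which $\sigma'\ne\wt\sigma''$ is joined to $E\cup\wt E$ by a bad path.
\end{lem}

\begin{proof}
Put $u=(\sigma'+\wt\sigma')/2$ and $w=(\sigma'-\wt\sigma')/2$. The product of the two Gibbs weights is $\exp(2\beta\sum_{x\sim y}(u_xu_y+w_xw_y))$. Given $u$, the field $w$ is therefore an Ising model at inverse temperature $2\beta$ on $\{u=0\}$, with prescribed values on $E\cup\wt E$. Sample its FK representation, and flip $w$ on every cluster that avoids $E\cup\wt E$. This preserves the law of the pair, and it exchanges the two configurations on those clusters. Let $\wt\sigma''$ be the new second configuration. It equals $\sigma'$ except on the clusters that meet $E\cup\wt E$, and $w$ is constant on each of these.
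\end{proof}

\subsection{Agreement in one square}\label{sec-one}

Let $S$ be an open square with $\overline S\subset U$. Let $S'$ and $S''$ be the concentric closed squares at distances $r$ and $2r$ from $\partial S$. We call $(S,S')$ \emph{generic} if a.s.\ the following holds for each loop of $\Gamma$. Neither of its coordinates has a local extremum on $\partial S$, and its $\ell^\infty$ distance from the center has no local extremum on $\partial S'$. A continuous function has only countably many local extreme values. So genericity holds for almost every position of $S$ and almost every $r$.

We explore $\sigma$ by revealing the spins outside $S$, and then following every interface from $\partial S$, in either direction, until it leaves $S$ or hits $S'$. Let $E$ be the set of revealed vertices. The vertices revealed along an interface are $+$ on its left and $-$ on its right, and they include both endpoints of each edge that it crosses. Let $\sigma'$ be obtained by resampling the spins outside $E$ from their conditional law. Define $\wt E$ and $\wt\sigma'$ in the same way from $\wt\sigma$, resampling independently.

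\begin{lem}\label{lem-one}
If $(S,S')$ is generic, then the probability that a bad path joins $S''$ to $E\cup\wt E$ tends to $0$ as $\delta\to0$.
\end{lem}

We first use winding numbers to force a bad path toward the tip of an explored interface. We then block it there with two half-circuits, one from each configuration, as in Aizenman's argument~\cite{Aiz80}. A related total variation continuity for CLE in the continuum is proved in~\cite{AMY25}.

\begin{proof}
Suppose not. By symmetry, there is $c_0>0$ such that along a subsequence, with probability at least $c_0$, there is a path $\alpha^\delta$ from $S''$ to $E\cup\wt E$ on which $\sigma'=-$ and $\wt\sigma'=+$. All four configurations have the Ising law. So we may assume that their loops converge a.s.\ to four nested $\CLE_3$'s $\Gamma,\wt\Gamma,\Gamma',\wt\Gamma'$.

An \emph{outer piece} of a loop is a maximal portion that avoids $S'$ and is not contained in $S$. It is either a whole loop, or an open arc whose two endpoints, called \emph{tips}, lie on $\partial S'$. Each tip is the end of a \emph{strand}, namely the arc that leads to it from $\partial S$. Let $T$ be the finite set of tips of $\Gamma$. Let $\mcl K$ be the closed set formed by $\CC\setminus S$, the outer pieces of $\Gamma$, and $T$.

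By~\eqref{eqn-hyp}, $\wt\Gamma$ has the same $\mcl K$, the same $T$ and the same oriented strands. By genericity, the discrete outer pieces and strands converge to the continuum ones. Hence $E\cup\wt E$ lies within distance $o(1)$ of $\mcl K$. Moreover, $\Gamma'$ has the same outer pieces as $\Gamma$, and $\wt\Gamma'$ has the same outer pieces as $\wt\Gamma$.

\medskip\noindent\textit{Step 1: the path approaches a tip.}
For $t>0$, put $\mcl K_t:=\mcl K\setminus\bigcup_{z\in T}B(z,t/2)$. We claim that a.s., for each small $t$, there is $\eta>0$ such that the following holds for all small $\delta$. If $\alpha^\delta$ exists, then it comes within distance $t$ of $T$ before it comes within distance $\eta$ of $\mcl K_t$.

Choose $\rho<r\wedge\dist(S,\partial U)$ which is not the diameter of a loop in any of the four collections, and such that some loop of $\Gamma$ of diameter at least $\rho$ meets $S$. Let $W(y)$ be the sum of the winding numbers about $y$ of the loops of $\Gamma$ with diameter at least $\rho$. Define $\wt W,W',\wt W'$ in the same way. Orientations alternate along nested loops, so these functions take values in $\{0,-1\}$.

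The loops counted in $W$ and in $\wt W$ have the same arcs in $S$, so $W-\wt W$ is constant on $S$. Since $W$ takes both of its values on $S$, this constant is $0$.

In $W'-W$ the outer pieces cancel. What remains is the winding number of a cycle supported on a compact subset of $S$. As the loops are simple and disjoint, this compact set meets $\mcl K$ only in $T$. The set $\mcl K\setminus T$ is connected and unbounded, so the winding number of the cycle vanishes near it. The same applies to $\wt W'-\wt W$. Hence there is $\eta\in(0,t)$ such that
\begin{equation}\label{eqn-wind}
W'(y)\text{ and }\wt W'(y)\text{ are defined and equal for all }y\in S\setminus\mcl K\text{ with }\dist(y,\mcl K_t)\le\eta .
\end{equation}

In the discrete model, the winding numbers of all loops about a vertex add up to $0$ if its spin is $+$, and to $-1$ if its spin is $-$. A loop of $\sigma'$ or $\wt\sigma'$ that surrounds one vertex of $\alpha^\delta$ surrounds all of $\alpha^\delta$, so it has diameter at least $\rho$. The discrete versions of $W'$ and $\wt W'$ therefore equal $-1$ and $0$ on $\alpha^\delta$.

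The path $\alpha^\delta$ must come within distance $t$ of $T$ or within distance $\eta$ of $\mcl K_t$, because it ends near $\mcl K$. Suppose that the second happens first for infinitely many $\delta$. The points at which it happens accumulate at some $y\in S$ with $\dist(y,\mcl K_t)=\eta$ and $\dist(y,T)\ge t$. In particular $y\notin\mcl K$. Passing to the limit gives $W'(y)=-1$ and $\wt W'(y)=0$, which contradicts~\eqref{eqn-wind}. This proves the claim.

\medskip\noindent\textit{Step 2: shielding the tips.}
Fix $t_0>0$ less than $r/2$ and less than half the side of $S'$. Let $z$ be a tip, with strand $\gamma$. Let $\gamma^\delta$ and $\wt\gamma^\delta$ be the corresponding strands of $\sigma$ and $\wt\sigma$. The \emph{final portion} of a strand is the part between its tip and its nearest visit, in time, to $\partial B(z,t_0)$.

The limiting loops are simple, disjoint and locally finite. So we can fix $N$ and $t_1>0$ such that, for small $\delta$, the following has probability at least $1-c_0/4$. There are at most $N$ tips, and within distance $t_1$ of each tip the only revealed vertices are those along the final portion of its strand, in both explorations. We work on this event and condition on both explorations. For the probability estimate, the disks and rays below are centered at the discrete tips, which converge to $z$.

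Within $B(z,t_0)$, the square $S'$ contains a quadrant with apex $z$. Choose an angular coordinate $\theta$ about $z$ in which this quadrant is $\{|\theta|\le\pi/4\}$. The final portion of $\gamma^\delta$, together with the ray $\{\theta=-\pi/8\}$, cuts $B(z,t_0)$ into two parts. Let $H^+$ be the part on the $+$ side of $\gamma^\delta$. We choose the sign of $\theta$ so that $H^+$ contains the sector $\{-\pi/8<\theta<\pi/4\}$. Define $H^-$ in the same way, using the $-$ side of $\wt\gamma^\delta$ and the ray $\{\theta=\pi/8\}$. The two strands have the same orientation, so $H^-$ contains the sector $\{-\pi/4<\theta<\pi/8\}$.

For $s\le t_1/10$, say that $z$ is \emph{shielded at scale $s$} if the following paths exist.
\begin{itemize}
\item[(a)] In $\sigma'$, a $+$ path in $H^+\cap\{4s<|y-z|<5s\}$ from the ray $\{\theta=-\pi/10\}$ to $\gamma^\delta$, and a $+$ path crossing the annulus $\{2s<|y-z|<7s\}$ inside the sector $\{|\theta|<\pi/16\}$.
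\item[(b)] In $\wt\sigma'$, a $-$ path in $H^-\cap\{4s<|y-z|<5s\}$ from the ray $\{\theta=\pi/10\}$ to $\wt\gamma^\delta$.
\end{itemize}

Let $V$ be the annulus $\{s<|y-z|<9s\}$ slit along $\{\theta=-\pi/8\}$. Let $V^+$ be the set of unrevealed vertices of $V\cap H^+$. Every vertex of $V\setminus V^+$ adjacent to $V^+$ is a revealed $+$ vertex. By monotonicity, the law of $\sigma'$ on $V^+$, given all other spins, dominates the restriction to $V^+$ of the Ising measure on $V$ with $-$ boundary conditions.

By Lemma~\ref{lem-mixing}(ii), a sample of the latter measure has, with probability at least $c$, both the radial path in~(a) and a $+$ path in $\{4s<|y-z|<5s\}$ from angle $-\pi/10$ to angle $2\pi-\pi/5$. The second path ends outside $H^+$. Stopped when it leaves $V^+$, it gives the first path in~(a). Thus (a) has conditional probability at least $c$. The same is true of~(b).

The configurations $\sigma'$ and $\wt\sigma'$ are independent, and the annuli for the scales $s_j=10^{-j}t_1$ are disjoint. So $z$ fails to be shielded at all of $s_1,\dots,s_n$ with probability at most $(1-c^2)^n$, for small $\delta$. Fix $n$ with $N(1-c^2)^n\le c_0/4$. Then with probability at least $c_0/2$, the path $\alpha^\delta$ exists and every tip is shielded at one of these scales. By Fatou's lemma, with positive probability this happens for infinitely many $\delta$.

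\medskip\noindent\textit{Step 3: conclusion.}
Work on this last event. Choose $t<s_n/2$ small enough that the following holds for each tip $z$. Every subarc of its strand $\gamma$ whose endpoints are at distance at least $s_n$ from $z$ lies in $\mcl K_t\setminus B(z,2t)$. By Step~1, for small $\delta$ an initial segment of $\alpha^\delta$ joins $S''$ to $\overline{B(z,t)}$ for some tip $z$, while staying at distance at least $\eta/2$ from $\mcl K_t$.

Consider a shield of this tip. The radial path in~(a) meets both of the other paths. So there is a vertex $v$ in the sector $\{|\theta|<\pi/16\}$ which is joined to $\gamma^\delta$ by a $+$ path of $\sigma'$ avoiding the ray $\{\theta=-\pi/8\}$, and to $\wt\gamma^\delta$ by a $-$ path of $\wt\sigma'$ avoiding the ray $\{\theta=\pi/8\}$. Close these two paths into a loop, using a subarc of $\gamma$ and two segments of length $o(1)$.

The strand $\gamma$ avoids the open quadrant. So the continuous lift of $\theta$ from $v$ along the first path ends at some $\theta_1\in[\pi/4,7\pi/4]$, up to $o(1)$. Along the second path it ends at $\theta_2-2\pi$, with $\theta_2$ in the same interval. Along the subarc of $\gamma$ it changes by $\theta_2-\theta_1$. The loop therefore winds once about $\overline{B(z,t)}$. It lies in $B(z,2t_0)$, so it does not wind about $S''$.

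The initial segment of $\alpha^\delta$ must thus meet this loop. It cannot meet the first path, since $\sigma'=-$ on $\alpha^\delta$. It cannot meet the second, since $\wt\sigma'=+$ on $\alpha^\delta$. It cannot meet the rest, which lies within distance $o(1)$ of $\mcl K_t$. This is a contradiction.
\end{proof}

\subsection{Agreement everywhere}\label{sec-three}

\begin{proof}[Proof of Proposition~\ref{prop-coupling}]
Let $K\subset U$ be a compact set that contains the spins on which $X^\delta$ depends. Write $K^s$ for its closed $\ell^\infty$ neighborhood of radius $s$. Fix $\ep$ with $K^{8\ep}\subset U$. Let $G_1$ be an $\ep$-grid, and let $G_2$ and $G_3$ be its translates by $(\ep/3,\ep/3)$ and $(2\ep/3,2\ep/3)$. The set $G_1\cap G_2$ is discrete and lies at distance $\ep/3$ from $G_3$. Choose $G_1$ and $r\ll\ep$ so that $(S,S')$ is generic for each square $S$ of $G_1$ that meets $K^{6\ep}$.

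We construct $(\sigma_i,\wt\sigma_i)$ for $i=1,2,3$, starting from $(\sigma_0,\wt\sigma_0)=(\sigma,\wt\sigma)$.

\medskip\noindent\textit{Step 1: the first grid.}
In every square of $G_1$ that meets $K^{6\ep}$, explore both configurations as in Section~\ref{sec-one}. Resample the unrevealed spins in these squares, using the coupling of Lemma~\ref{lem-swap}. Given the explorations, different squares are resampled independently, so Lemma~\ref{lem-one} applies to each of them. With probability $1-o(1)$ as $\delta\to0$, the configurations $\sigma_1$ and $\wt\sigma_1$ agree at all vertices of $K^{6\ep}$ at distance more than $2r$ from $G_1$.

\medskip\noindent\textit{Step 2: the second grid.}
Resample all spins in the squares of $G_2$ that meet $K^{3\ep}$, again using Lemma~\ref{lem-swap}. On the event of Step~1, the two boundary conditions differ only within distance $3r$ of $G_1\cap G_2$. So every vertex of $K^{3\ep}$ at which $\sigma_2\ne\wt\sigma_2$ is joined to that neighborhood by a path on which $\sigma_2$ is constant. The configuration $\sigma_2$ has the Ising law. By Lemma~\ref{lem-mixing}, outside an event of probability at most $C\ep^{-2}(r/\ep)^c$, all disagreements in $K^{3\ep}$ lie within distance $\ep/10$ of $G_1\cap G_2$.

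\medskip\noindent\textit{Step 3: the third grid.}
Resample all spins in the squares of $G_3$ whose closures meet $K$. On the events above, the two boundary conditions are identical, and we use the same new spins for both copies. Then $\sigma_3=\wt\sigma_3$ on $K$, and so $X^\delta(\sigma_3)=X^\delta(\wt\sigma_3)$.

\medskip
For either copy on its own, each step is a resampling from the conditional law given a $\sigma$-algebra which contains all spins outside a family of squares. Each step thus preserves the Ising law. The squares are conditionally independent, so the Efron--Stein inequality gives
\[
\EE\big[(X^\delta(\sigma_i)-X^\delta(\sigma_{i-1}))^2\big]\le2\,\mcl E^\delta(\ep),
\]
and likewise for $\wt\sigma_i$. Therefore
\[
\limsup_{\delta\to0}\EE\big|X^\delta(\sigma)-X^\delta(\wt\sigma)\big|\le6\limsup_{\delta\to0}\sqrt{2\mcl E^\delta(\ep)}+C\ep^{-2}(r/\ep)^c .
\]
Let $r\to0$ and then $\ep\to0$.
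\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-msrble}]
Let $(\Gamma,X)$ and $(\wt\Gamma,\wt X)$ be two copies of the limit which have the same restriction of the loops to $U$, and are conditionally independent given this restriction. By Skorokhod's theorem, for each $\delta$ in the subsequence we can sample $\sigma$ given $(\Gamma,X)$ in such a way that $(\Gamma^\delta,X^\delta(\sigma))\to(\Gamma,X)$ in probability. Sample $\wt\sigma$ given $(\wt\Gamma,\wt X)$ by the same rule. Then~\eqref{eqn-hyp} holds, and Proposition~\ref{prop-coupling} gives $X=\wt X$ a.s. Two conditionally independent copies of a random variable are a.s.\ equal only if it is determined by the conditioning.
\end{proof}

\subsection{Proof of quenched convergence}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The mean of the random measure $\mcl Q^\delta$ is the law of $\Omega^\delta$. These laws are tight, so the random measures $\mcl Q^\delta$ are tight. Let $(\Gamma,\mcl Q)$ be a subsequential limit of $(\Gamma^\delta,\mcl Q^\delta)$. For bounded continuous $F$ and $H$, we have $\EE[H(\Gamma^\delta)\mcl Q^\delta(F)]=\EE[H(\Gamma^\delta)F(\Omega^\delta)]$. Passing to the limit shows that $\EE[\mcl Q\mid\Gamma]=\mcl Q(\Gamma)$.

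If $F$ is a local observable in $D$, then $\mcl Q(F)$ is a function of $\Gamma$, by Theorems~\ref{thm-stable} and~\ref{thm-msrble}. Hence $\mcl Q$ and $\mcl Q(\Gamma)$ a.s.\ give the same integral to $F$. Both measures are a.s.\ carried by the Borel set in Lemma~\ref{lem-arcs}. On that set, countably many local observables separate points and therefore generate the Borel $\sigma$-algebra. Their products are again local observables. By the monotone class theorem, $\mcl Q=\mcl Q(\Gamma)$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-indep}]
Let $F_1,\dots,F_k$ be local observables in pairwise disjoint open sets. For small $\delta$ they depend on disjoint sets of edges, so $\mcl Q^\delta(F_1\cdots F_k)=\prod_i\mcl Q^\delta(F_i)$. By Theorem~\ref{thm-main}, the same identity holds a.s.\ for $\mcl Q(\Gamma)$. This proves the conditional independence. If $F$ is a local observable in $U$, then Theorems~\ref{thm-stable} and~\ref{thm-msrble} show that $\EE[F(\Omega)\mid\Gamma]$ is determined by the restriction of $\Gamma$ to $U$. This proves the second assertion.
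\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sw}]
Let $\mcl Q_n^\delta$ be the conditional law of $\Omega_n^\delta$ given $\sigma_n$. This is also its conditional law given the whole past. Let $\widehat\Omega^\delta_n$ denote the loops of $\omega_n$, colored by $\sigma_{n+1}$. All of these variables are tight, so consider a joint subsequential limit.

By Theorem~\ref{thm-main}, the limit of $\mcl Q_n^\delta$ is $\mcl Q(\Gamma_n)$. Hence $\Omega_n$ has conditional law $\mcl Q(\Gamma_n)$ given the past. Next, whether two large loops bound the same cluster can be read from their orientations and their nesting. The nesting is determined by winding numbers, which pass to the limit. So $\widehat\Omega_n$ is obtained from $\Omega_n$ by recoloring its clusters, independently of the past. Finally, $(\Gamma^\delta_{n+1},\widehat\Omega^\delta_n)$ has the same law as $(\Gamma^\delta,\Omega^\delta)$. By Theorem~\ref{thm-known}, $\Gamma_{n+1}$ is the $\CLE_3$ determined by $\widehat\Omega_n$. This identifies the limit.
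\end{proof}

\appendix

\section{Basic lemmas for the Ising model and CLE}\label{sec-app}

The proofs in this appendix do not use Sections~\ref{sec-stable} and~\ref{sec-coupling}.

\subsection{Mixing and crossings of spins}

\begin{proof}[Proof of Lemma~\ref{lem-mixing}]
Let $\mcl Z(s,\tau)$ be the partition function of $O\setminus K$, with spins $s$ on $K$ and spins $\tau$ outside $O$. The ratio $\mcl Z(s,\tau)/\mcl Z(s,-)$ is the expectation of an increasing function under the boundary conditions $(s,-)$. It is therefore increasing in $s$. The same holds with the roles of $s$ and $\tau$ exchanged. Hence
\[
u(s,\tau):=\log\frac{\mcl Z(s,\tau)\mcl Z(-,-)}{\mcl Z(s,-)\mcl Z(-,\tau)}
\]
is increasing in both variables, and
\[
0\le u(s,\tau)\le u(+,+)=2\log\frac{\mcl Z(+,+)}{\mcl Z(+,-)}.
\]
The ratio $\mcl Z(+,-)/\mcl Z(+,+)$ is the probability, under the wired FK measure on $O\setminus K$, that no open path joins $K$ to the complement of $O$. It is at least $c$, by (F1) and the FKG inequality, since dual circuits in finitely many small annuli block all such paths. So $u$ is bounded.

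The law of the spins in $K$ given $\tau$ is proportional to $e^{u(s,\tau)}$ times a function of $s$ alone. These laws are thus uniformly comparable to one another, and to their mixture under $\PP_\infty$. This proves~(i), since $\xi$ is independent of $\sigma$.

For (ii), (F1) and the FKG inequality give open crossings of all $k$ rectangles with probability at least $c$ under $\PP_\infty$. Given $\omega$, they all have spin $+$ with probability at least $2^{-k}$. Now apply~(i). For (iii), apply (ii) in a geometric sequence of annuli. Each contains a circuit of a prescribed spin with conditional probability at least $c$, and such a circuit blocks paths of the opposite spin.
\end{proof}

\subsection{Arcs determine the loops}

\begin{proof}[Proof of Lemma~\ref{lem-arcs}]
We use the following standard almost sure properties of $\CLE_{16/3}$; see~\cite{She09,MSW17,MW17}. No arc is traced twice, whether by one loop or by two. No loop traces an arc of $\partial D$, and no point of $\partial D$ is visited twice. A loop that meets $\partial D$ visits it in clockwise order, and the contact sets of distinct loops do not interlace. Choose a Borel set of full measure on which these properties hold.

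Countably many local observables determine the colored arcs in $D$. Since no arc is traced twice, these arcs determine the loops contained in $D$, and the excursions from $\partial D$ of the remaining loops. It remains to group the excursions into loops.

For an excursion $e$, let $I(e)$ be the open clockwise arc of $\partial D$ from its initial point to its terminal point. As $e$ ranges over the excursions of a loop $\ell$, the arcs $I(e)$ are the components of $\partial D\setminus\ell$. Let $a$ be the initial point of one such excursion. Suppose that $e'$ is an excursion of another loop and that $a\notin I(e')$. Since the contact sets are disjoint and do not interlace, $I(e')$ is strictly contained in $I(e)$ for some excursion $e$ of $\ell$.

The excursions of $\ell$ are therefore exactly those whose arcs are maximal among the arcs $I(\cdot)$ that do not contain $a$. The loop $\ell$ is their concatenation in clockwise order.
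\end{proof}

\end{document}
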